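\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amssymb, amsmath, amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Critical exponents and scaling limit for avalanches of the anisotropic Bak-Sneppen model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the one-dimensional Bak-Sneppen model in which the least fit vertex is updated together with $l$ vertices on its left and $r>6l$ vertices on its right. This includes the standard anisotropic model, $l=0$ and $r=1$. We prove that the avalanches obey asymptotically exact power laws, with exponents that are independent of $(l,r)$ and differ from the mean-field ones, and that their range and duration have a universal joint scaling limit throughout the critical window. The exponents are determined by a single number $\nu$, the growth rate of the distance across a random series-parallel network. At criticality the range and the duration have tail exponents $\frac{\nu-1}{\nu}$ and $\frac{\nu-1}{\nu+1}$, the probability of an infinite avalanche vanishes like $(p-p_c)^{\nu-1}$, and in the stationary regime the jumps of the least fit vertex have tail exponent $\frac{2}{\nu}$.
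\end{abstract}

\section{Introduction and main results}

In the evolution model of Bak and Sneppen \cite{BS}, $N$ vertices are placed on a circle and each carries a {\em fitness} in $(0,1)$. One step of the dynamics selects the vertex $x$ of least fitness and {\em updates} the vertices $x-l,\ldots,x+r$, that is, gives them new independent uniform fitnesses. We call this the $(l,r)$-model. The original model has $l=r=1$, and the $(0,1)$-model is known as the anisotropic Bak-Sneppen model \cite{HR,MDMZ}.

The model owes its fame to simulations in which power laws appear although no parameter has been tuned. They appear in the distance between successive least fit vertices, and in the sizes of the bursts of activity called avalanches. Simulations also indicate that the exponents are universal, with one class for $l=r$ and another for $l\neq r$ \cite{HR,GD}. In this paper we prove these power laws, and their universality, for all $r>6l$.

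Following Gillett, Meester and Nuyens \cite{GMN}, we define avalanches directly on the infinite graph.

\begin{definition}
A $p$-avalanche on $\mathbb{Z}$ starts with all fitnesses equal to $1$. At the first step the vertex $x_1=0$ is selected and $-l,\ldots,r$ are updated. The dynamics then continues for as long as some vertex is active, that is, has fitness at most $p$. The sequence $(x_1,x_2,\ldots)$ of selected vertices is the path of the avalanche, and its length $S\le\infty$ is the duration. The updated vertices form an integer interval $\xi=[-L,R]$, and $W=L+R+1$ is the range.
\end{definition}

The avalanche critical value is
\[ p_c=\inf\{p:\PP_p(W=\infty)>0\}. \]

Rigorous work has mostly concerned the location and the meaning of $p_c$. For the symmetric rule, Meester and Znamenski \cite{MZ1,MZ2} showed that it is non-trivial and related it to the stationary distribution. Bounds on transitive graphs were obtained in \cite{GMN} by comparison with branching processes and site percolation. H\'enard \cite{H2} recently proved that on $\mathbb{Z}^d$ the transition is sharp and the stationary fitnesses become independent and uniform on $(p_c,1)$.

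Much less is known about the power laws. The scaling theory of \cite{PMB} assumes that they hold and derives relations between the exponents. For the $(0,1)$-model, Maslov, De Los Rios, Marsili and Zhang \cite{MDMZ} found a closed equation for the law of the range, deduced that the mean duration diverges with exponent $2$, and computed the other exponents numerically. For the same model, H\'enard \cite{H1} proved sharpness, the asymptotics of the mean range, finiteness of the critical avalanche, and the bounds
\[ \PP_{p_c}(R\ge n)\ge cn^{-1/2},\qquad \EE_{p_c}[R^{1/3}]=\infty,\qquad \PP_p(W=\infty)\ge c(p-p_c). \]
He left open whether the critical tail exponent exists, even in the logarithmic sense. As far as we know, this was open for every $(l,r)$-model.

Our approach is to compare the avalanche with a random network. The hypothesis $r>6l$ enters only through the following easy bound, a weighted version of the branching process argument in \cite{GMN}.

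\begin{proposition}\label{left}
If $r>6l$, there are $p_1\in(1-e^{-2/r},1)$ and $c,C>0$ such that $\PP_p(L>n)\le Ce^{-cn}$ for all $n$ and all $p\le p_1$.
\end{proposition}
\noindent{\bf Proof:}
If $l=0$, then $L=0$. Otherwise let $p_1=2/(r+1)$, which is admissible because $\log\frac{r+1}{r-1}>\frac2r$, and let $\beta=l/(l+1)$. Then
\[ \Sigma:=\sum_{j=-l}^r\beta^j<l(1+1/l)^{l+1}\le 3l+1\le 1/p_1. \]
The middle inequality is an equality for $l=1$, and for $l\ge2$ it follows from the binomial estimate $(1+1/l)^{l+1}\le e+\frac{3}{2l}$. Every step but the first selects a fitness at most $p$ that was drawn at an earlier step, which we call its parent. The sum of $\beta^{x_i}$ over the steps of generation $k$ has mean at most $(p_1\Sigma)^k$. Hence $\EE_p\beta^{l-L}\le(1-p_1\Sigma)^{-1}$.~\hfill$\Box$\\

The network is a continuous-time version of the random series-parallel graph of Hambly and Jordan \cite{HJ}. Start with one edge joining two terminals. Independently, each edge is replaced by two edges in series at rate $2$, and by two edges in parallel at rate $1$. Let $D_s$ be the graph distance between the terminals at time $s$, and put
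\begin{equation}\label{nu}
\nu=\lim_{s\to\infty}\frac1s\log\EE D_s.
\end{equation}
We shall see that the limit exists and that $1<\nu<2$. Our first main result is the following, where $\sim$ means that the ratio tends to $1$.

\begin{theorem}\label{thm1}
Let $r>6l$. There are constants $C_1,\ldots,C_4\in(0,\infty)$, depending on $(l,r)$, such that
\begin{align}
\PP_{p_c}(W>n)&\sim C_1\,n^{-(\nu-1)/\nu}, &n&\to\infty,\label{e1}\\
\PP_{p_c}(S>n)&\sim C_2\,n^{-(\nu-1)/(\nu+1)}, &n&\to\infty,\label{e2}\\
\PP_p(W=\infty)&\sim C_3\,(p-p_c)^{\nu-1}, &p&\downarrow p_c,\label{e3}\\
\EE_p[W^2]/\EE_p[W]&\sim C_4\,(p_c-p)^{-\nu}, &p&\uparrow p_c.\label{e4}
\end{align}
\end{theorem}

Behind these power laws lies a scaling limit. It depends on the model only through a unit of length and a unit of time.

\begin{theorem}\label{thm2}
There is a function $\Phi:\mathbb{R}\times(0,\infty)\times[0,\infty)\to[0,\infty)$, with $\Phi(0,x,z)>0$, for which the following holds. For every $(l,r)$ with $r>6l$ there are $a,b>0$ such that, with
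\[ \Lambda_\eps=a\eps^{-\nu},\qquad \sigma_\eps=ab\,\eps^{-\nu-1},\qquad p=1-(1-p_c)e^{-\lambda\eps}, \]
we have, for all $\lambda\in\mathbb{R}$, $x>0$ and $z\ge0$,
\[ \lim_{\eps\downarrow0}\ \eps\Lambda_\eps\Big(1-\EE_p\big[e^{-zS/\sigma_\eps};\,W\le x\Lambda_\eps\big]\Big)=\Phi(\lambda,x,z). \]
\end{theorem}

The third result involves no threshold at all, and so expresses self-organised criticality directly. Run the model on the circle in its stationary regime, and let $J_N\in(-N/2,N/2]$ be the displacement of the least fit vertex in one step.

\begin{theorem}\label{thm3}
Let $r>6l$. As $N\to\infty$, $J_N$ converges in distribution to a random variable $J$, and for some $C_5\in(0,\infty)$,
\[ \PP(J>n)\sim\PP(J<-n)\sim C_5\,n^{-2/\nu},\qquad n\to\infty. \]
\end{theorem}

The relations between these exponents are those predicted in \cite{MDMZ}, where the numerical value $0.299(3)$ is found for the exponent in (\ref{e1}). This corresponds to $\nu\approx1.43$. Combining our results with two from \cite{H1}, which are not used elsewhere in the paper, we obtain the following bounds.

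\begin{corollary}\label{cor}
We have $\frac75\le\nu\le\frac32$. In particular, the tail exponent of the critical duration lies in $[\frac16,\frac15]$, whereas its mean-field value is $\frac12$.
\end{corollary}

In Section \ref{sec2} we derive an evolution equation for the avalanche as its threshold increases. Section \ref{sec3} shows that, after normalisation, its main part is the equation for distances in the network. In Section \ref{sec4} we prove that this equation forgets its initial condition exponentially fast. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec5}, and Theorem \ref{thm3} in Section \ref{sec6}. Section \ref{sec7} contains the proof of the corollary and discusses the cases we do not cover, among them the symmetric model.

\section{An evolution equation for the avalanche}\label{sec2}

From now on $r>6l$. We transform the fitnesses into standard exponential variables, so that the threshold $p$ becomes the {\em level} $t=-\log(1-p)$. Let $t_c$ and $t_1$ correspond to $p_c$ and $p_1$. Then $t_1>2/r$, and we only consider levels $t<t_1$. We write $\Gamma_t$ for the path, and $S_t,\xi_t,L_t,R_t,W_t$ for the other quantities, dropping $t$ when it is clear. Independent copies are marked with a tilde.

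If all levels use the same fitnesses, then $\Gamma_t$ is an initial segment of $\Gamma_{t+h}$. When at most $n$ vertices are active, the avalanche ends within $n$ more steps with probability at least $e^{-t(l+r+1)n}$. Together with Proposition \ref{left}, this shows that the events $\{S<\infty\}$, $\{W<\infty\}$ and $\{R<\infty\}$ agree almost surely.

For a finite path $\gamma_1$ and a vertex $y\in\xi(\gamma_1)$, let $\gamma_1\oplus_y\gamma_2$ be $\gamma_1$ followed by $y+\gamma_2$. The next proposition is Maslov's hierarchy equation \cite{Mas}, written for paths. A rigorous graphical version is due to Meester and Znamenski \cite{MZ1}.

\begin{proposition}\label{hier}
For every finite path $\gamma$, the probability $\pi_t(\gamma)=\PP(\Gamma_t=\gamma)$ satisfies
\[ \frac{d}{dt}\pi_t(\gamma)=\sum_{\gamma_1\oplus_y\gamma_2=\gamma}\pi_t(\gamma_1)\pi_t(\gamma_2)-|\xi(\gamma)|\,\pi_t(\gamma). \]
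\end{proposition}
\noindent{\bf Proof:}
Given $\Gamma_t=\gamma_1$, the final fitnesses on $\xi(\gamma_1)$ are known only to exceed $t$, so their excesses are independent standard exponentials. With probability $e^{-h|\xi(\gamma_1)|}$ none of them lies in $(t,t+h]$, and then $\Gamma_{t+h}=\gamma_1$. Two or more lie there with probability $O(h^2)$. For each $y\in\xi(\gamma_1)$, the fitness of $y$ is the only one there with probability $h+O(h^2)$. In that case an independent $t$-avalanche starts at $y$. Given that its path is $y+\gamma_2$, we have $\Gamma_{t+h}=\gamma_1\oplus_y\gamma_2$ with probability $1-O(h)$. The errors are uniform in $t$, and $\gamma$ has finitely many decompositions.~\hfill$\Box$\\

Summing over $\gamma$ gives
\begin{equation}\label{weak}
\frac{d}{dt}\EE f(\Gamma_t)=\EE\sum_{y\in\xi_t}\big(f(\Gamma_t\oplus_y\tilde\Gamma_t)-f(\Gamma_t)\big),
\end{equation}
which, like all differential relations below, is understood in integrated form. We use (\ref{weak}) in two situations. In the first, $f$ is bounded and supported on finite paths with $R\le x$. The sums then converge absolutely because $\EE L$ is bounded. In the second, $\EE W_t<\infty$. Then every bounded $f$ is allowed, and by monotone convergence applied to $f\wedge N$, so is every $f\ge0$ that does not decrease when a path is extended.

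For $q\ge0$ and real $x\ge0$, define
\[ w_t(x)=1-\EE\big[e^{-qS_t};R_t\le x\big],\qquad u_t(x)=\PP(R_t>x), \]
so that $u$ is the case $q=0$. For a non-increasing function $w\ge0$ put
\[ Q(w)(x)=\int_0^x\big(w(y)-w(x)\big)w(x-y)\,dy=(w*w)(x)-w(x)\int_0^xw. \]
Write $\|w\|_N=\int_0^N|w|$. Then $Q(w)\ge0$, and
\begin{equation}\label{Qnorm}
\|Q(w)\|_N\le\tfrac12\|w\|_N^2,\qquad \int_0^\infty Q(w)=\tfrac12\Big(\int_0^\infty w\Big)^2\quad\text{if $w$ is integrable.}
\end{equation}

\begin{proposition}\label{evol}
For every $q\ge0$ we have $\partial_tw_t=Q(w_t)+{\cal E}_t$, where
\begin{equation}\label{err}
0\le{\cal E}_t(x)\le\EE\big[L_tw_t(x)+w_t(x-R_t);\,R_t\le x\big].
\end{equation}
In particular $\|{\cal E}_t\|_N\le C\|w_t\|_N$, with $C$ depending only on $(l,r)$.
\end{proposition}
\noindent{\bf Proof:}
Equation (\ref{weak}) with $f=e^{-qS}1_{\{R\le x\}}$ gives
\[ \partial_tw(x)=\EE\Big[e^{-qS}\sum_{y=-L}^Rw(x-y);\,R\le x\Big]. \]
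Since $w(y)-w(x)=\EE[e^{-qS};y<R\le x]$, replacing the sum by $\int_0^Rw(x-y)\,dy$ turns the right-hand side into $Q(w)(x)$. As $w(x-y)$ is non-decreasing in $y$, this integral lies between the sums over $0\le y\le R-1$ and over $1\le y\le R$. Each of the $L$ terms with $y<0$ is at most $w(x)$.~\hfill$\Box$\\

Note that $Q$ does not involve $q$. This will let us treat range and duration together.

Let $m(t)=\EE R_t=\int u_t$, $\chi(t)=\EE W_t$ and $t_*=\sup\{t<t_1:m(t)<\infty\}$. We show in Section \ref{sec53} that $t_*=t_c$. For the $(0,1)$-model the next proposition is essentially contained in \cite{MDMZ,H1}, and identity (\ref{ES}) goes back to \cite{Mas,MZ2}.

\begin{proposition}\label{means}
We have $0<t_*<t_1$. For $t<t_*$ all moments of $S_t$ and $W_t$ are finite, and
\begin{equation}\label{ES}
\EE S_t=\exp\int_0^t\chi(v)\,dv.
\end{equation}
There is $b>0$ such that at level $t_*-\eps$, as $\eps\downarrow0$,
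\[ m=\frac2\eps+O(1),\qquad \chi=\frac2\eps+O(1),\qquad \EE S\sim b\,\eps^{-2}. \]
\end{proposition}
\noindent{\bf Proof:}
By (\ref{Qnorm}) and Proposition \ref{evol}, $y=\|u_t\|_N$ satisfies $y'\le y^2/2+Cy$ for every $N$. Hence $t_*>0$, and if $t_*<t_1$, then $m(t)\to\infty$ as $t\uparrow t_*$. Below $t_*$ we have $m^2/2\le m'\le m^2/2+Cm$. As $m(0)=r$, this gives $t_*\le2/r<t_1$. Integrating $(1/m)'=-1/2+O(1/m)$ from $t_*-\eps$ to $t_*$ gives the estimate for $m$, and $\chi-m$ is bounded.

Let $t<t_*$ and $T=S\wedge N$. By (\ref{weak}), $(\EE T)'\le\chi\,\EE T$, so $\EE S<\infty$. Then $(\EE S)'=\chi\,\EE S$, which gives (\ref{ES}) and the asymptotics of $\EE S$. Finally $W\le(l+r+1)S$, so (\ref{weak}) and the log-convexity of moments give
\[ (\EE T^k)'\le(l+r+1)\sum_{j=1}^k\binom kj\EE T^{k-j+1}\,\EE T^j\le C_k\,\EE S\;\EE T^k. \]
Apply Gronwall's inequality and let $N\to\infty$.~\hfill$\Box$

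\section{The min-plus flow}\label{sec3}

We first explain how the network arises, and then collect the properties of its distance that we need.

\subsection{Intuition}

Ignore the error term in Proposition \ref{evol}, so that $\partial_tu=Q(u)$ and $m'=m^2/2$. The function $f=u/m$ is a probability density. (Its discrete counterpart is used in \cite{H1} for moment estimates.) Let $V(x)=\int_x^\infty f$, and change time by $ds=\frac12m\,dt$. Then
\begin{equation}\label{norm}
\partial_sf=2Q(f)-f=2\,(f*f-f)+(2fV-f).
\end{equation}
If $X$ and $\tilde X$ are independent with density $f$, then $f*f$ is the density of $X+\tilde X$, and $2fV$ is the density of $X\wedge\tilde X$. So (\ref{norm}) describes a length that is put in series with an independent copy at rate $2$, and in parallel at rate $1$. The critical level has moved to $s=\infty$, and no parameter is left to tune.

In discrete time this recursion is Pemantle's min-plus tree \cite{AC}; see \cite{HJ,DHLZ} for its growth. We need more than a growth rate, namely a stability estimate strong enough to absorb the error term.

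\subsection{The flow}

Let ${\cal M}$ be the Banach space of signed measures on $[0,\infty)$ with norm $\int(1+x)^2\,d|\mu|$. Let $\mu\diamond\tilde\mu$ be the image of $\mu\otimes\tilde\mu$ under the minimum, and $B(\mu,\tilde\mu)=\frac23\,\mu*\tilde\mu+\frac13\,\mu\diamond\tilde\mu$. The {\em min-plus flow} is the equation
\begin{equation}\label{flow}
\partial_s\mu_s=3B(\mu_s,\mu_s)-3\mu_s,
\end{equation}
which for probability densities is (\ref{norm}). Since $B$ is a bounded bilinear map on ${\cal M}$, solutions are unique and depend smoothly on $\mu_0$. The flow commutes with dilations.

If $\mu_0\in{\cal M}$ is a probability measure, give the edges of the network at time $s$ independent lengths with law $\mu_0$. Conditioning on the first replacement shows that the law of the distance between the terminals solves (\ref{flow}). We write $V_s(x)=\mu_s(x,\infty)$ for its tail, $M_s$ for its mean and $M_s^{(2)}$ for its second moment.

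\begin{proposition}\label{basic}
Suppose that $V_0$ is convex and $M_0>0$, and let $X,\tilde X$ be independent with law $\mu_s$. Then $V_s$ is convex for all $s$, and
\begin{equation}\label{mom}
\partial_sV\ge V(1-V),\qquad M'=M+\int_0^\infty V^2,\qquad (M^{(2)})'=M^{(2)}+4M^2+\EE(X\wedge\tilde X)^2.
\end{equation}
In particular $M\le M'\le2M$, and $\rho=M^{(2)}/M^2$ satisfies $\rho'\le5-\rho$.
\end{proposition}
\noindent{\bf Proof:}
Given the binary tree of replacements, but not their types, the law of the distance is obtained from $\mu_0$ by repeated application of $B$. So for convexity it suffices to show that $B$ preserves laws with convex tails. These laws are the mixtures of uniform laws on intervals $[0,\alpha]$, $\alpha\ge0$. We may therefore take $\mu$ and $\tilde\mu$ uniform on $[0,\alpha]$ and $[0,\beta]$, with $\alpha\le\beta$. The case $\alpha=0$ is clear. Otherwise, on $[0,\alpha]$ the sum has density $x/(\alpha\beta)$ and the minimum has density $(\alpha+\beta-2x)/(\alpha\beta)$, so the density of $B(\mu,\tilde\mu)$ is constant there. On $[\alpha,\infty)$ both densities are non-increasing.

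Next, $\partial_sV=2\,\PP(X+\tilde X>x)+V^2-3V$ and $\PP(X+\tilde X>x)\ge2V-V^2$, which gives the inequality in (\ref{mom}). The two identities follow by integrating (\ref{flow}). For the last claim use $(X\wedge\tilde X)^2\le X\tilde X$.~\hfill$\Box$\\

For $A\ge5$, let ${\cal K}_A$ be the set of laws with convex tail, mean $1$ and second moment at most $A$. This set is convex, and it is complete for the metric
\[ d(\mu,\tilde\mu)=\int_0^\infty(1+x)\,|V(x)-\tilde V(x)|\,dx. \]
Write $\hat\mu$ for the dilation of $\mu$ that has mean $1$. By Proposition \ref{basic}, the maps $\Psi_s:\mu_0\mapsto\hat\mu_s$ form a semigroup on ${\cal K}_A$.

For a law in ${\cal K}_A$, the inequalities of Paley-Zygmund and Markov give $V(1/2)\ge1/(4A)$ and $V(8A)\le1/(8A)$. By convexity,
\begin{equation}\label{low}
V(x)\ge\frac1{4A},\qquad -V'(x)\ge\frac1{64A^2}\qquad\text{for almost all }x\in(0,\tfrac12).
\end{equation}

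\section{A contraction principle}\label{sec4}

In this section constants depend only on $A$.

\begin{proposition}\label{contr}
There are $C,\kappa>0$ such that $d(\Psi_s\mu,\Psi_s\tilde\mu)\le Ce^{-\kappa s}d(\mu,\tilde\mu)$ for all $\mu,\tilde\mu\in{\cal K}_A$ and $s\ge0$.
\end{proposition}

We linearise the flow, make the linear equation Markovian by a Doob transform, and apply Harris' theorem. This is a known route for non-conservative linear semigroups, see \cite{BCGM}. What makes it work uniformly here is the Harnack inequality (\ref{harnack}) below.

We use Harris' theorem in the form given by Hairer and Mattingly \cite[Theorem 1.3]{HM}. Let $P$ be a Markov kernel on $[0,\infty)$ with $\int y\,P(x,dy)\le x/2+4$ for all $x$. Suppose that the measures $P(x,\cdot)$, $x\le20$, dominate a common measure of mass $\alpha>0$. Then there are $\beta>0$ and $\vartheta<1$, depending only on $\alpha$, such that
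\begin{equation}\label{harris}
\int(1+\beta x)\,d|\eta P|\le\vartheta\int(1+\beta x)\,d|\eta|
\end{equation}
for every signed measure $\eta$ of total mass zero.\\

\noindent{\bf Proof of Proposition \ref{contr}:}
Fix $s$ and a solution $(\mu_v)_{0\le v\le s}$ of (\ref{flow}) with $\mu_0\in{\cal K}_A$. Linearising the equation for the tail gives
\begin{equation}\label{lin}
\partial_vg_v=4\,\mu_v*g_v+(2V_v-3)g_v.
\end{equation}
One solution is $k_v(x)=-xV_v'(x)$, the density of $x\mu_v(dx)$, as is seen by multiplying (\ref{flow}) by $x$.

\medskip\noindent{\em Step 1: a Harnack inequality.}
Let $Z$ be the process with independent increments that jumps at rate $4$, a jump at time $\tau$ having law $\mu_\tau$. Define
\[ \omega_v(x)=\EE\exp\int_v^s\Big(1+2V_\tau(x+Z_\tau-Z_v)\Big)d\tau. \]
This function is non-increasing in $x$, and solves the adjoint of (\ref{lin}):
\[ -\partial_v\omega_v(x)=4\int\omega_v(x+y)\,\mu_v(dy)+(2V_v(x)-3)\,\omega_v(x),\qquad \omega_s=1. \]
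By convexity and (\ref{mom}), whenever $V_v(x)>0$ we have, for $\tau\ge v$ and $y\ge0$,
\[ V_\tau(y)-V_\tau(x+y)\le1-V_\tau(x)\le\partial_\tau\log V_\tau(x). \]
The integral of the right-hand side over $[v,s]$ is at most $-\log V_v(x)$. Therefore
\begin{equation}\label{harnack}
V_v(x)^2\,\omega_v(0)\le\omega_v(x)\le\omega_v(0).
\end{equation}
For any solution of (\ref{lin}), $\int\omega_vg_v$ is constant in $v$. Taking $g=k$ and using (\ref{low}), we find
\begin{equation}\label{omega}
M_s=\int\omega_0k_0\ge\omega_0(0)\int_0^{1/2}V_0^2\,k_0\ge c\,\omega_0(0).
\end{equation}

\medskip\noindent{\em Step 2: mixing.}
Let $Y$ be the jump process in which, at rate $4$, a move from $x$ to $x+y$ is proposed, with $y$ drawn from $\mu_v$, and is accepted with probability $\omega_v(x+y)/\omega_v(x)$. By the product rule, if $g$ solves (\ref{lin}), then $\omega_vg_v$ solves the forward equation of $Y$.

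We check that the kernel taking $Y_v/M_v$ to $Y_{v+7}/M_{v+7}$ satisfies the hypotheses of (\ref{harris}), uniformly in $v$ and $s$. Since $M\le M'$, for $\tau\ge v$ we have
\begin{equation}\label{lyap}
\EE\Big[\frac{Y_\tau}{M_\tau}\,\Big|\,Y_v\Big]\le\frac{1}{M_\tau}\Big(Y_v+4\int_v^\tau M\Big)\le e^{-(\tau-v)}\frac{Y_v}{M_v}+4.
\end{equation}
Now suppose that $Y_v\le20M_v$, so that $Y_v\le M_{v+7}/40$. Let $I=[M_{v+7}/40,M_{v+7}/20]$. Since $M'\le2M$, we have $I\subset[0,M_\tau/2]$ for $\tau\in[v+6,v+7]$. With probability $4e^{-28}$ there is exactly one proposal in $[v,v+7]$, and it comes after time $v+6$. By (\ref{low}) the proposed position has density at least $1/(64A^2M_{v+7})$ on $I$. By (\ref{low}) and (\ref{harnack}), a position in $I$ is accepted with probability at least $1/(16A^2)$. This gives the common lower bound.

Apply (\ref{harris}) on successive intervals of length $7$, and (\ref{lyap}) on the remaining interval. If $g$ solves (\ref{lin}) and $\int g_s=0$, then $\omega_0g_0$ has mass zero. Using (\ref{omega}), we get
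\begin{equation}\label{mix}
\int\Big(1+\frac{x}{M_s}\Big)|g_s|\le Ce^{-\kappa s}\int(1+x)\,\omega_0|g_0|\le Ce^{-\kappa s}M_s\int(1+x)|g_0|.
\end{equation}

\medskip\noindent{\em Step 3: interpolation.}
Start the flow from $(1-\alpha)\mu+\alpha\tilde\mu\in{\cal K}_A$, where $0\le\alpha\le1$. Then $h_v=\partial_\alpha V_v$ solves (\ref{lin}), with $h_0=\tilde V-V$. Put
\[ \theta=\partial_\alpha\log M_s=\frac1{M_s}\int h_s=\frac1{M_s}\int\omega_0h_0,\qquad g=h-\theta k. \]
By (\ref{omega}), $|\theta|\le Cd(\mu,\tilde\mu)$. Hence $\int(1+x)|g_0|\le Cd(\mu,\tilde\mu)$, while $\int g_s=0$. The tail of $\hat\mu_s$ is $V_s(M_sx)$, and its derivative in $\alpha$, in the space $L^1((1+x)dx)$, is $g_s(M_sx)$. By (\ref{mix}) this derivative has norm at most $Ce^{-\kappa s}d(\mu,\tilde\mu)$. Integrate over $\alpha$.~\hfill$\Box$

\begin{corollary}\label{fixed}
The semigroup $\Psi$ has a unique fixed point $\mu_*$ in ${\cal K}_A$. It does not depend on $A$, and it has a non-increasing density $f_*$. If $V_*$ is its tail, then the limit (\ref{nu}) exists and
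\[ \nu=1+\int_0^\infty V_*^2\in(1,2). \]
\end{corollary}
\noindent{\bf Proof:}
For large $T$ the map $\Psi_T$ is a strict contraction. Its unique fixed point is fixed by every $\Psi_s$, since these maps commute, and it is the same for all $A$ since ${\cal K}_5\subset{\cal K}_A$. Along the flow started from $\mu_*$ the number $V_s(0)>0$ is constant, so it equals $1$ by (\ref{mom}). Hence there is no atom at $0$, and $\mu_*$ has a density. Also $M_s=e^{\nu_*s}$, where $\nu_*=1+\int V_*^2\in(1,2)$.

Give the edges of the network lengths with law $\mu_*$. Let $X_s$ be the length of the shortest path between the terminals, and $G_s$ its number of edges. A path with $D_s$ edges has conditional mean length $D_s$, so $e^{\nu_*s}=\EE X_s\le\EE D_s\le\EE G_s$. Conditioning on the first replacement shows that the density of $\EE[G_s;X_s\in dx]$ solves (\ref{lin}) with initial value $f_*$. Hence $\EE G_s=\int\omega_0f_*\le Ce^{\nu_*s}$ by (\ref{omega}), and $\nu=\nu_*$.~\hfill$\Box$

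\section{The scaling limit of the avalanche}\label{sec5}

We first approach $t_*$ from below, then pass through the critical window, and finally read off the exponents.

\subsection{Below the critical level}

\begin{proposition}\label{sub}
There is $a>0$ such that, with $\Lambda_\eps=a\eps^{-\nu}$,
\begin{equation}\label{profile}
\eps\Lambda_\eps\,u_{t_*-\eps}(\Lambda_\eps x)\to2f_*(x)\quad\text{in }L^1(0,\infty),\qquad\eps\downarrow0.
\end{equation}
Moreover, at level $t_*-\eps$,
\begin{equation}\label{moments}
\frac{\EE W^2}{\EE W}\sim2\Lambda_\eps,\qquad \frac{\EE W^3}{\EE W}\le C\eps^{-2\nu},\qquad \frac{\EE[WS]}{\EE S}\le C\eps^{-\nu},\qquad \frac{\EE S^2}{\EE S}\le C\eps^{-\nu-1}.
\end{equation}
\end{proposition}
\noindent{\bf Proof:}
For $t=t_*-\eps$ let $s=\frac12\int_0^tm$. By Proposition \ref{means}, $s+\log\eps$ converges as $\eps\downarrow0$, and $1/m\le Ce^{-s}$. In this proof, let $\mu_s$ be the law with density $u_t/m(t)$. Its tail is convex, and its moments are $M_s=\EE R^2/(2m)$ and $M_s^{(2)}=\EE R^3/(3m)$. Repeating the computation (\ref{norm}) with the error term gives
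\[ \partial_s\mu_s=3B(\mu_s,\mu_s)-3\mu_s+\eta_s,\qquad \eta_s=\frac2{m^2}\Big({\cal E}_t(x)\,dx-\mu_s\int{\cal E}_t\Big). \]
For $k=0,1,2$, the bound (\ref{err}) and the inequality $m\,\EE R^k\le\EE R^{k+1}=(k+1)\int x^ku$ give
\[ \int x^k{\cal E}\le\EE L\int x^ku+\EE\int(x+R)^ku(x)\,dx\le C\int x^ku. \]
Hence $\int x^k\,d|\eta_s|\le Ce^{-s}\int x^k\,d\mu_s$. The moment computations of Proposition \ref{basic} now become
\begin{equation}\label{pert}
(\log M_s)'=1+\int\hat V_s^2+O(e^{-s}),\qquad \rho'\le5-(1-Ce^{-s})\rho,
\end{equation}
where $\hat V_s$ is the tail of $\hat\mu_s$. So $\rho$ is bounded, and all $\hat\mu_s$ lie in one set ${\cal K}_A$.

Choose $T$ such that $\Psi_T$ contracts distances on ${\cal K}_A$ by a factor $\frac12$. After dilation by $1/M_s$, both $(\mu_{s+v})_{v\le T}$ and the exact flow started from $\mu_s$ are bounded in ${\cal M}$, uniformly in $s$, and the error term has norm $O(e^{-s})$. By Gronwall's inequality the two differ by $O(e^{-s})$ in ${\cal M}$ at time $T$. The same then holds for their means and for their $d$-distance. A dilation by $1+O(e^{-s})$ moves a law with bounded second moment by $O(e^{-s})$ in the metric $d$. Thus $d(\hat\mu_{s+T},\Psi_T\hat\mu_s)\le Ce^{-s}$, and
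\[ d(\hat\mu_{s+T},\mu_*)\le\tfrac12\,d(\hat\mu_s,\mu_*)+Ce^{-s}. \]
It follows that $d(\hat\mu_s,\mu_*)$ decays exponentially in $s$.

By (\ref{pert}), $(\log M_s)'-\nu$ is therefore integrable, so $M_s\sim a\eps^{-\nu}$ for some $a>0$. This gives the first two estimates in (\ref{moments}), since all moments of $W-R$ are bounded. The convex functions $\hat V_s$ converge to $V_*$, so their derivatives converge almost everywhere, and Scheff\'e's lemma gives (\ref{profile}).

For the other two estimates, let $\Delta_y$ be the increase in the range when $\Gamma$ is extended to $\Gamma\oplus_y\tilde\Gamma$. Then $\sum_y\Delta_y$ is at most $W\tilde W$, and also at most $\tilde W^2$. Hence
\[ \sum_{y\in\xi}\big((W+\Delta_y)(S+\tilde S)-WS\big)\le W^2\tilde S+S\tilde W^2+W\tilde W\tilde S. \]
By (\ref{weak}), $(\EE[WS])'\le2\,\EE W^2\,\EE S+\chi\,\EE[WS]$, and likewise $(\EE S^2)'=2\,\EE[WS]\,\EE S+\chi\,\EE S^2$. With (\ref{ES}) these give
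\[ \Big(\frac{\EE[WS]}{\EE S}\Big)'\le2\,\EE W^2\le C\eps^{-\nu-1},\qquad \Big(\frac{\EE S^2}{\EE S}\Big)'=2\,\EE[WS]. \]
Integrate the first relation, and then the second.~\hfill$\Box$

\subsection{The critical window}

We need the following stability estimate for $Q$. The value of its constant matters.

\begin{proposition}\label{stab}
Let $w$ and $\tilde w$ be non-negative and non-increasing in $x$, with $\partial_tw=Q(w)+{\cal E}$ and $\partial_t\tilde w=Q(\tilde w)+\tilde{\cal E}$. Then
\[ \frac{d}{dt}\|w-\tilde w\|_N\le\tfrac12\big(\|w\|_N+\|\tilde w\|_N\big)\,\|w-\tilde w\|_N+\|{\cal E}\|_N+\|\tilde{\cal E}\|_N. \]
\end{proposition}
\noindent{\bf Proof:}
Put $g=w-\tilde w$, $\bar w=(w+\tilde w)/2$ and $F(x)=\int_0^x\bar w$. Then
\[ Q(w)(x)-Q(\tilde w)(x)=\int_0^x\big(2\bar w(x-y)-\bar w(x)\big)g(y)\,dy-F(x)g(x). \]
The kernel is non-negative. Multiplying by the sign of $g(x)$ and integrating over $[0,N]$ therefore gives at most
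\[ \int_0^N|g(y)|\Big(2F(N-y)-\big(F(N)-F(y)\big)-F(y)\Big)dy\le F(N)\,\|g\|_N, \]
as required.~\hfill$\Box$\\

Fix $z\ge0$, take $q=z/\sigma_\eps$ with $\sigma_\eps=b\Lambda_\eps/\eps$, and set
\[ w^\eps_\lambda(x)=\eps\Lambda_\eps\,w_{t_*+\lambda\eps}(\Lambda_\eps x). \]
Proposition \ref{evol} becomes
\begin{equation}\label{scaled}
\partial_\lambda w_\lambda^\eps=Q(w_\lambda^\eps)+{\cal E}^\eps_\lambda,\qquad \|{\cal E}_\lambda^\eps\|_N\le C\eps\,\|w_\lambda^\eps\|_N.
\end{equation}

\begin{proposition}\label{window}
For all $\lambda\in\mathbb{R}$ and $x>0$, $w^\eps_\lambda(x)$ converges as $\eps\downarrow0$ to a finite limit $\Phi(\lambda,x,z)$ that does not depend on $(l,r)$. The limit is non-decreasing in $\lambda$, continuous and non-increasing in $x$, and satisfies
\begin{equation}\label{scaling}
\Phi(\lambda,x,z)=c^{1-\nu}\,\Phi(c\lambda,c^{-\nu}x,c^{1+\nu}z),\qquad c>0.
\end{equation}
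\end{proposition}
\noindent{\bf Proof:}
Fix $N$ and let $K\ge1$. Constants may depend on $N$ and $z$, but not on $K$.

\medskip\noindent{\em Step 1: the entrance of the window.}
Since $w(x)-u(x)=\EE[1-e^{-qS};R\le x]$, we have
\begin{equation}\label{taylor}
0\le u(x)+q\,\EE S-w(x)\le\tfrac12q^2\,\EE S^2+q\,\EE[S;R>x].
\end{equation}
At level $t_*+\lambda\eps$ we have $\eps m\to2/|\lambda|$ and $\eps\Lambda_\eps q\,\EE S\to z/\lambda^2$, uniformly in $\lambda\in[-K,-1]$. So on this interval
\begin{equation}\label{apriori}
\|w_\lambda^\eps\|_N\le\frac2{|\lambda|}+\frac{Nz}{\lambda^2}+o(1).
\end{equation}
After rescaling, the right-hand side of (\ref{taylor}) has $\|\cdot\|_N$-norm at most
\[ \eps\Lambda_\eps q\,\EE S\,\Big(\frac{Nq\,\EE S^2}{2\,\EE S}+\frac{\EE[RS]}{\Lambda_\eps\,\EE S}\Big). \]
Put $\phi_K(x)=2K^{\nu-1}f_*(K^\nu x)+zK^{-2}$. Proposition \ref{sub}, applied at level $t_*-K\eps$, gives
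\begin{equation}\label{entrance}
\limsup_{\eps\downarrow0}\|w^\eps_{-K}-\phi_K\|_N\le CK^{-2-\nu}.
\end{equation}

\medskip\noindent{\em Step 2: convergence for $\lambda\le-1$.}
Let $\tilde w^{\tilde\eps}$ be defined in the same way for a second model with $r>6l$, possibly the same one. The function $\phi_K$ is common to both. By Proposition \ref{stab}, (\ref{scaled}), (\ref{apriori}) and (\ref{entrance}), for $\lambda\in[-K,-1]$,
\[ \limsup_{\eps,\tilde\eps\downarrow0}\|w^\eps_\lambda-\tilde w^{\tilde\eps}_\lambda\|_N\le CK^{-2-\nu}\exp\int_1^K\Big(\frac2v+\frac{Nz}{v^2}\Big)dv\le CK^{-\nu}. \]
Let $K\to\infty$. Thus, for every $N$, $w^\eps_\lambda$ converges in $L^1(0,N)$ to a limit $\Phi(\lambda,\cdot,z)$ that does not depend on the model.

\medskip\noindent{\em Step 3: convergence for $-1\le\lambda\le T$.}
Given $T>0$, choose $\delta>0$ with $\|\Phi(-1,\cdot,z)\|_\delta<1/(T+1)$. By (\ref{Qnorm}) and (\ref{scaled}), $y=\|w^\eps_\lambda\|_\delta$ satisfies $y'\le y^2/2+C\eps y$, so it is bounded on $[-1,T]$, uniformly for small $\eps$. By monotonicity, $\|w^\eps_\lambda\|_N\le\lceil N/\delta\rceil y$ is bounded as well. Proposition \ref{stab} now extends the conclusion of Step 2 to $[-1,T]$.

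\medskip\noindent{\em Step 4: properties of the limit.}
Take $\Phi$ non-increasing and right-continuous in $x$. It is non-decreasing in $\lambda$ because $w^\eps_\lambda$ is. Replacing $\eps$ by $c\eps$ gives (\ref{scaling}). Passing to the limit in (\ref{scaled}) gives $\partial_\lambda\Phi=Q(\Phi)$. Since $0\le Q(w)(x)\le2w(x/2)\|w\|_x$, it follows that $\Phi$ is locally Lipschitz in $\lambda$. By (\ref{scaling}), $\Phi(\lambda,c^\nu x,0)=c^{1-\nu}\Phi(c\lambda,x,0)$, so $\Phi(\lambda,\cdot,0)$ is continuous. The same holds for $z>0$, because $w(x)-w(y)\le u(x)-u(y)$ for $x<y$. Finally, monotone functions that converge locally in $L^1$ to a continuous limit converge pointwise.~\hfill$\Box$

\subsection{The exponents}\label{sec53}

The last ingredient is a version of the explosion argument of Meester and Znamenski \cite[Lemma 3.1]{MZ1}.

\begin{proposition}\label{expl}
For every $\delta\in(0,\frac12)$ there is $K$ such that, if $hx\,u_t(x)\ge K$ and $t+h<t_1$, then $\PP(R_{t+h}=\infty)\ge(1-\delta)u_t(x)$.
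\end{proposition}
\noindent{\bf Proof:}
Put $\alpha=u_t(x)$. For $v\ge t$, restricting the integral that defines $Q(u_v)(3x/2)$ to $[x/2,x]$ gives $\partial_vu_v(3x/2)\ge\frac12x\alpha\,(\alpha-u_v(3x/2))$. Hence
\[ u_v(3x/2)\ge\alpha\big(1-e^{-(v-t)x\alpha/2}\big). \]
Apply this estimate successively for $k=0,1,\ldots$, with length $(3/2)^kx$ and level increment $\frac14(3/4)^kh$. The increments add up to $h$. As long as the current tail probability is at least $\alpha/2$, step $k$ multiplies it by at least $1-\exp(-(9/8)^kK/16)$. For large $K$ the product of these factors exceeds $1-\delta$.~\hfill$\Box$\\

\noindent{\bf Proof of Theorems \ref{thm1} and \ref{thm2}:}
By (\ref{scaling}),
\begin{equation}\label{power}
\Phi(0,x,0)=\Phi(0,1,0)\,x^{-(\nu-1)/\nu},
\end{equation}
and $\Phi(0,1,0)>0$ because $\Phi(0,\cdot,0)\ge\Phi(-1,\cdot,0)=2f_*$. Hence also $\Phi(0,x,z)\ge\Phi(0,x,0)>0$. Choosing $\eps$ with $\Lambda_\eps=n$, we get
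\[ \PP(R_{t_*}>n)\sim\Phi(0,1,0)\,a^{-1/\nu}\,n^{-(\nu-1)/\nu}. \]
By Proposition \ref{left} the same holds for $W_{t_*}$. In particular, the avalanche at level $t_*$ is almost surely finite.

Write $\Phi(\lambda,\infty,z)$ for the limit as $x\to\infty$, and let $\theta_\eps=\eps\Lambda_\eps\,\PP(R_{t_*+\eps}=\infty)$. Clearly $\limsup\theta_\eps\le\Phi(1,\infty,0)$. For the converse, apply Proposition \ref{expl} at level $t_*+(1-\delta)\eps$, with $h=\delta\eps$ and length $x\Lambda_\eps$. The product in its hypothesis converges to $\delta x\,\Phi(1-\delta,x,0)$, which by (\ref{power}) exceeds $K$ when $x$ is large. For such $x$,
\[ \liminf_{\eps\downarrow0}\theta_\eps\ge(1-\delta)\,\Phi(1-\delta,x,0). \]
The right-hand side is positive, and by (\ref{scaling}) it is at least $(1-\delta)^\nu\Phi(1,\infty,0)$. Hence $\theta_\eps\to\Phi(1,\infty,0)\in(0,\infty)$. This shows that $t_*=t_c$. Since $p-p_c\sim(1-p_c)(t-t_c)$, we have proved (\ref{e1}) and (\ref{e3}), and (\ref{e4}) is contained in (\ref{moments}).

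For the duration take $z=1$. At level $t_c$ we have $0\le w(x)-\EE[1-e^{-qS}]\le u(x)$. Rescale, and let $\eps\downarrow0$ and then $x\to\infty$. By (\ref{power}),
\[ \eps\Lambda_\eps\,\EE\big[1-e^{-S_{t_c}/\sigma_\eps}\big]\to\Phi(0,\infty,1). \]
To see that this limit is positive, replace $S_{t_c}$ by the smaller variable $S_{t_c-K\eps}$. The inequality $1-e^{-y}\ge y-y^2/2$ and (\ref{moments}) then give the lower bound $K^{-2}(1-CK^{-\nu-1})$, which is positive for large $K$. Thus $1-\EE e^{-qS_{t_c}}\sim cq^{\alpha}$ as $q\downarrow0$, with $c>0$ and $\alpha=(\nu-1)/(\nu+1)$. For $0<\alpha<1$, Karamata's Tauberian theorem \cite[Corollary 8.1.7]{BGT} states that this is equivalent to $\PP(S_{t_c}>n)\sim cn^{-\alpha}/\Gamma(1-\alpha)$. This proves (\ref{e2}).

Finally, Proposition \ref{window} is Theorem \ref{thm2} with $R$ in place of $W$. For any $\delta\in(0,x)$, the two expressions differ by at most
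\[ \eps\Lambda_\eps\Big(\PP\big((x-\delta)\Lambda_\eps<R\le x\Lambda_\eps\big)+\PP\big(L+1>\delta\Lambda_\eps\big)\Big). \]
This vanishes as $\eps\downarrow0$ and then $\delta\downarrow0$, by Proposition \ref{left} and the continuity of $\Phi$ in $x$.~\hfill$\Box$

\section{Jumps in the stationary regime}\label{sec6}

For $t<t_c$ let $\zeta$ be the last vertex of the path $\Gamma_t$. Define a probability measure $\PP^*_t$ on pairs $(\Gamma,y)$ by
\[ \EE_t^*F=\frac1{\chi(t)}\,\EE\sum_{y\in\xi_t}F(\Gamma_t,y). \]
Under $\PP^*_t$ the avalanche is biased by its range, and given the avalanche, $y$ is uniform on $\xi$. If the avalanche is extended at $y$, the least fit vertex jumps by $y-\zeta$.

The chain on the circle regenerates whenever an avalanche updates all vertices, so it has a unique stationary distribution.

\begin{proposition}\label{jumplaw}
As $N\to\infty$, $J_N$ converges in distribution to $J$, where for ${\cal A}\subset\mathbb{Z}$,
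\begin{equation}\label{J}
\PP(J\in{\cal A})=\int_0^{t_c}\frac{\chi(t)}{\EE S_t}\,\PP_t^*(y-\zeta\in{\cal A})\,dt.
\end{equation}
\end{proposition}
\noindent{\bf Proof:}
Since $(1/\EE S)'=-\chi/\EE S$, formula (\ref{J}) defines a probability measure. Fix $t<t_c$, and let $H$ be the number of indices $i<S$ with $x_{i+1}-x_i\in{\cal A}$. By (\ref{weak}), $(\EE H)'=\chi\,\EE H+\chi\,\PP^*(y-\zeta\in{\cal A})$. Hence $\EE H_t/\EE S_t$ equals the integral in (\ref{J}) taken over $[0,t]$.

Let $S^N$ and $H^N$ be the corresponding quantities for a $t$-avalanche on the circle. Once all fitnesses have exceeded $t$, the dynamics on the circle is a succession of $t$-avalanches. Seen from their origins these are independent and identically distributed, and there is one extra jump between consecutive avalanches. By stationarity and the law of large numbers,
\[ \frac{\EE H^N}{\EE S^N}\le\PP(J_N\in{\cal A})\le\frac{\EE H^N+1}{\EE S^N}. \]
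The avalanches on the circle and on $\mathbb{Z}$ can be coupled to agree until the circle is covered, so the range on the circle is $W\wedge N$. Identity (\ref{ES}) holds on the circle with the same proof, and therefore $\EE S^N\le\EE S$. On $\{W<N/2\}$ we have $S^N=S$ and $H^N=H$. It follows that
\[ \EE[S^N;W\ge N/2]\le\EE[S;W\ge N/2]\to0, \]
so $\EE S^N\to\EE S$ and $\EE H^N\to\EE H$. Now let $t\uparrow t_c$.~\hfill$\Box$\\

Let $Y$ have law $x\,d(-f_*)(x)$, which is a probability measure on $(0,\infty)$. Let $U$ and $\tilde U$ be uniform on $(0,1)$, with $Y,U,\tilde U$ independent. We show that a large avalanche ends at a uniform position in its range.

\begin{proposition}\label{unif}
Under $\PP^*_{t_c-\eps}$, the pair $\big(W/\Lambda_\eps,(\zeta+L)/W\big)$ converges in distribution to $(Y,U)$ as $\eps\downarrow0$.
\end{proposition}
\noindent{\bf Proof:}
Write $t=t_c-\eps$ and $\Lambda=\Lambda_\eps$. Let $g$ be smooth with compact support in $(0,\infty)$, and $G(x)=xg(x)$. Since $G$ is Lipschitz and $\EE L$ is bounded, (\ref{profile}) gives
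\[ \EE^*_tg(W/\Lambda)=\frac\Lambda\chi\,\EE G(R/\Lambda)+O(1/\chi)\to\int G'f_*=\EE g(Y). \]
So the first coordinate converges.

Fix $k$ and put $\alpha_k=\PP(W_{t_c}\le k)$. Let $I$ be an interval, and let $j\in I$ be at distance at least $k$ from both ends. A path $\tilde\gamma$ of range at most $k$ can be attached at the vertex $j-\zeta(\tilde\gamma)$. It then ends at $j$, and its range stays inside $I$. So for $v\le t$, Proposition \ref{hier} gives
\[ \frac{d}{dv}\PP(\xi_v=I,\zeta_v=j)\ge\alpha_k\,\PP(\xi_v=I)-|I|\,\PP(\xi_v=I,\zeta_v=j), \]
and hence
\[ \PP(\xi_t=I,\zeta_t=j)\ge\alpha_k\int_0^te^{-(t-v)|I|}\,\PP(\xi_v=I)\,dv. \]
Now let $g\ge0$ be continuous with compact support in $(0,\infty)\times(0,1)$. For small $\eps$ it follows that
\[ \EE_t^*\,g\Big(\frac W\Lambda,\frac{\zeta+L}W\Big)\ge\alpha_k\int_0^t\frac{\chi(v)}{\chi(t)}\,\EE_v^*\Big[e^{-(t-v)W}\sum_{j=0}^{W-1}g\Big(\frac W\Lambda,\frac jW\Big)\Big]dv. \]
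Substitute $v=t-h/\Lambda$. Since $\nu>1$, we have $t_c-v\sim\eps$ for each fixed $h$. By the first part and Fatou's lemma, the lower limit of the right-hand side is at least
\[ \alpha_k\int_0^\infty\EE\big[Ye^{-hY}g(Y,U)\big]dh=\alpha_k\,\EE g(Y,U). \]
The critical avalanche is finite, so $\alpha_k\to1$. As all the measures involved are probability measures, this lower bound for every $g$ implies convergence in distribution.~\hfill$\Box$\\

\noindent{\bf Proof of Theorem \ref{thm3}:}
By Proposition \ref{unif}, $(y-\zeta)/\Lambda_\eps$ converges in distribution to $Y(\tilde U-U)$. Also $\chi/\EE S\sim2\eps/b$, and (\ref{moments}) gives $\PP^*(|y-\zeta|>n)\le C\eps^{-2\nu}n^{-2}$. Substitute $t=t_c-hn^{-1/\nu}$ in (\ref{J}) and multiply by $n^{2/\nu}$. The integrand is then at most $Ch\min\{1,h^{-2\nu}\}$, which is integrable since $\nu>1$. By dominated convergence,
\[ n^{2/\nu}\,\PP(J>n)\to\int_0^\infty\frac{2h}b\,\PP\big(aY(\tilde U-U)>h^\nu\big)\,dh\in(0,\infty). \]
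Since $\tilde U-U$ is symmetric, $n^{2/\nu}\,\PP(J<-n)$ has the same limit.~\hfill$\Box$

\section{Final remarks and extensions}\label{sec7}

We first prove the numerical bounds on $\nu$. For the $(0,1)$-model, H\'enard \cite{H1} showed that $\EE R_{t_c}^{1/3}=\infty$, and that for each $t$ there is a probability measure $\varrho_t$ on $[0,1]$ with $\PP(R_t>n)=\int y^n\varrho_t(dy)$ for all integers $n\ge0$.\\

\noindent{\bf Proof of Corollary \ref{cor}:}
The first of these results and (\ref{e1}) give $(\nu-1)/\nu\le1/3$, so $\nu\le3/2$. The second and (\ref{profile}) show that $f_*$ is a limit of completely monotone functions, so it is completely monotone. Thus a variable $X$ with law $\mu_*$ is exponential with a random mean $\Theta$, where $\EE\Theta=1$ and $\EE X^2=2\,\EE\Theta^2$. Given $\Theta$ and $\tilde\Theta$, the minimum $X\wedge\tilde X$ is exponential with mean $T=\Theta\tilde\Theta/(\Theta+\tilde\Theta)$. Jensen's inequality, for the law biased by $\Theta\tilde\Theta$, gives
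\[ \nu-1=\EE T\ge\frac1{2\,\EE\Theta^2}=\frac1{\EE X^2}. \]
Also $\EE(X\wedge\tilde X)^2=2\,\EE T^2\le\frac12$, since $T^2\le\Theta\tilde\Theta/4$. The last identity in (\ref{mom}) therefore gives $(2\nu-1)\EE X^2\le\frac92$. Hence $2\nu-1\le\frac92(\nu-1)$, that is, $\nu\ge\frac75$.~\hfill$\Box$\\

The constants in Theorem \ref{thm1} depend on the model, but some combinations of them do not. For instance, the proof shows that $C_3C_4/(1-p_c)=2\,\Phi(1,\infty,0)$ for all $r>6l$.

By reflection, our results also hold for $l>6r$. The hypothesis $r>6l$ was used only to know that $L$ has an exponential tail at some level above the one at which $\EE R$ diverges. The three theorems hold for every $(l,r)$-model with this property. In view of the simulations in \cite{HR,GD} we expect it whenever $r>l$, but we have not proved it for $l<r\le6l$.

Finally, the symmetric model is not covered. There $\EE L$ diverges together with $\EE R$, and the error term in Proposition \ref{evol} can no longer be neglected. The existence of its critical exponents remains open.

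\end{document}
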